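# Maximal growth of Sobolev norms for the Schrödinger equation on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Schrödinger equation with a smooth bounded time-dependent potential on a torus, Bourgain proved that Sobolev norms grow more slowly than any power of time. We show that this fails on every closed manifold of dimension at least three, for a suitable metric. The $H^s$ norm can grow like $t^{s/2}$, which is the largest possible rate. In dimension at least five, and on an explicit analytic four-manifold, the potential can be time-periodic, and the Floquet operator then has absolutely continuous spectrum. We also construct manifolds on which polynomial growth occurs for every driving frequency.

## 1. Introduction

Let $(M,g)$ be a closed Riemannian manifold. Consider
$$i\partial_tu=-\Delta_gu+V(t,x)u,\tag{1}$$
with propagator $U(t,t')$. Call $V$ *admissible* if it is real and smooth, and it and all its derivatives are bounded on $\mathbb R\times M$. An elementary energy estimate (Lemma 1) gives
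$$\|U(t,0)\|_{H^s\to H^s}\le C_s(1+t)^{s/2}.\tag{2}$$

### Previous results

On the manifolds where (1) is understood, much more than (2) is true. The bound $O(t^\epsilon)$, for every $\epsilon>0$, was proved:

- on $\mathbb T^d$ by Bourgain [B2], and on all flat tori by Berti and Maspero [BM];
- on Zoll manifolds and certain surfaces of revolution by Delort [D1] (see also [MR, BGMR2]);
- for steep globally integrable quantum systems, including compact simply connected Lie groups, by Bambusi and Langella [BL].

For analytic potentials on tori there are logarithmic bounds in several cases [B1, Wa]. For small analytic quasi-periodic potentials on $\mathbb T^d$, solutions are bounded for most frequencies [EK]. The known unbounded solutions of (1) with admissible $V$ [B1, Ch] grow subpolynomially. The polynomial growth in [EKS] uses a potential that is rough in time.

With smooth time dependence, polynomial growth is known when the unperturbed operator behaves like one of first order, such as the harmonic oscillator or $\sqrt{-\Delta}$ on a Zoll manifold. See Delort [D2], Maspero [M1, M2], and [GY, BGMR1, Th]. These results rest on equally spaced spectrum and resonant driving, and the bounded perturbations in [D2, M1, M2] are pseudodifferential operators.

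To my knowledge, no example of polynomial growth was known for (1) with admissible $V$ on any closed manifold.

### New results

**Theorem 1.** Let $M$ be any closed manifold of dimension $d\ge3$. There is a smooth metric $g$ on $M$ with the following property. For every $\alpha\in(0,1]$ there are an admissible $V$ and a nonzero $w_\infty\in L^2(M)$ such that
$$\|U(t,0)u_0\|_{H^s}\asymp t^{\alpha s/2}\qquad(t\ge1)$$
for every $s>0$ and every $u_0\in H^s$ not orthogonal to $w_\infty$.

The metric can agree with any given metric outside any given ball. On $S^2\times\mathbb T^{d-2}$ one can instead take $g$ analytic and arbitrarily $C^\infty$-close to the product metric, with $V$ arbitrarily small.

So (2) is sharp, and every smaller power also occurs. The growth holds at all large times, for an open dense set of smooth data.

**Theorem 2.** Let $M$ be any closed manifold of dimension $d\ge5$, or let $M=\mathrm{Nil}^3\times\mathbb T$, where $\mathrm{Nil}^3$ is the Heisenberg nilmanifold. There are a smooth metric $g$ and a smooth real potential $V_*$, periodic in time with some period $T$, such that the following holds for $V=\varepsilon V_*$ and every $\varepsilon>0$.

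The Floquet operator $U(T,0)$ has an infinite-dimensional reducing subspace $\mathcal V$ on which its spectrum is absolutely continuous. For every $s>0$ and every $u_0\in H^s$ not orthogonal to $\mathcal V$,
$$\|U(t,0)u_0\|_{H^s}\asymp t^{s/2}\qquad(t\ge1).$$
On $\mathrm{Nil}^3\times\mathbb T_\theta$ the metric is analytic and $V_*=2\cos(\theta-4\pi t)$.

**Theorem 3.** For each $k\ge6$ there is a closed analytic Riemannian manifold of dimension $3k+2$, with an analytic map $\theta:M\to\mathbb T$, with the following property. For **every** $\omega>0$, $\varepsilon>0$ and $s>0$, the potential $V=2\varepsilon\cos(\theta-\omega t)$ gives
$$\|U(t,0)\|_{H^s\to H^s}\ge c\,t^{\frac s2-\frac{2s}{k-1}}\qquad(t\ge1).$$

On these manifolds, no condition on the frequency and no smallness of $V$ restores stability.

The metrics we use are special. We do not settle the case of surfaces, or that of time-periodic potentials in dimension three.

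### Methods and their sources

Maspero [M1] transports energy along an arithmetic progression of eigenvalues. We find substitutes for such a progression inside the spectrum of a Laplacian.

For Theorem 1 we steer a wave packet through an infinite sequence of finite progressions. These are quantum versions of Nekhoroshev's resonant channels for non-steep Hamiltonians [N]. The steering uses averaging in the spirit of Weinstein [We], together with resonant two-level pulses.

For Theorems 2 and 3 we use the Landau levels of a nilmanifold, and we lock an additional angle to the cyclotron phase so that a potential can act on that phase. A first-order term cancels the resulting zero-point energy, as in Smilansky's model [S] at critical coupling.

The classical counterpart of these results is Mather acceleration [BT, DLS].

**Notation.** We write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $D=-i\partial$. The norm $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. Inner products are linear in the first argument.

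## 2. Two general lemmas

**Lemma 1.** Let $V$ be admissible, and let $\Theta(t)$ be the measure of $\{\tau\in[0,t]:\partial_tV(\tau,\cdot)\not\equiv0\}$. Then for $s\ge0$,
$$\|U(t,0)\|_{H^s\to H^s}\le C_s(1+\Theta(t))^{s/2}.$$

*Proof.* Choose $c$ so that $A(t)=-\Delta_g+V(t)+c\ge1$. Then $\|A^ku\|\asymp\|u\|_{H^{2k}}$ uniformly in $t$. If $u$ solves (1), then $A^ku$ solves (1) with source $i(\partial_tA^k)u$. The operator $\partial_tA^k$ has order $2k-2$, and it vanishes when $\partial_tV$ does. Hence
$$\|u(t)\|_{H^{2k}}\le C\|u(0)\|_{H^{2k}}+C\,\Theta(t)\sup_{[0,t]}\|u\|_{H^{2k-2}}.$$
Induction on $k$ and interpolation finish the proof. ∎

Let $w$ be piecewise smooth on a time interval. Its *defect* for a Hamiltonian $H(t)$ is $\int\|(i\partial_t-H(t))w\|\,dt$ plus the sum of the norms of its jumps.

**Lemma 2 (Cook's method).** Suppose $w$ has finite defect for (1) on $[t_0,\infty)$. Then $w_\infty=\lim_{t\to\infty}U(0,t)w(t)$ exists, and $\|w_\infty\|=\lim\|w(t)\|$.

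If moreover $\|w(t)\|_{H^{-s}}\le Ct^{-a}$, then every $u_0\in H^s$ with $\langle u_0,w_\infty\rangle\ne0$ satisfies $\|U(t,0)u_0\|_{H^s}\ge ct^a$ for $t\ge1$.

*Proof.* The defect is the total variation of $U(0,t)w(t)$, so the limit exists. Then $\langle U(t,0)u_0,w(t)\rangle\to\langle u_0,w_\infty\rangle$, and duality gives the bound for large $t$. For bounded $t$, use conservation of the $L^2$ norm. ∎

## 3. Proof of Theorem 1

### 3.1. The model

Give $S^2\times\mathbb T^{d-2}$ its product probability measure. Let $(\vartheta,\varphi)$ be spherical coordinates, and let $z$ be the first torus coordinate. Let $L_1,L_2$ and $L_3=D_\varphi$ be the angular momentum operators. For an integer $b\ge1$, put
$$H_0=-\Delta_{S^2}-\Delta_{\mathbb T^{d-2}}+b^{-1}L_3D_z .$$

The principal symbol is positive definite and defines an analytic metric $g_0$. Its volume has density $\rho^2$ with respect to the product measure, where $\rho=\mathrm{const}\cdot(1-\sin^2\vartheta/4b^2)^{-1/4}$. Since $H_0$ is in divergence form for the product measure, the unitary map $w\mapsto w/\rho$ carries $H_0$ to
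$$-\Delta_{g_0}+W,\qquad W=(H_0\rho)/\rho.\tag{3}$$
The smooth real function $W$ will be included in the potential. As $b\to\infty$, $g_0$ tends to the product metric and $W\to0$ in $C^\infty$.

Let $Y_{l,k}$ be the normalized spherical harmonics with the standard phases. The functions $e(l,k,p)=Y_{l,k}e^{5ibpz}$, $p\in\mathbb Z$, are eigenfunctions of $H_0$ with integer eigenvalues
$$\lambda(l,k,p)=l(l+1)+5kp+25b^2p^2.\tag{4}$$

Fix a Gevrey function $\chi\in C_c^\infty(-1,1)$ with $\frac1{2\pi}\int|\chi|^2=1$ such that
$$\hat\chi(\xi)=\frac1{2\pi}\int\chi(\varphi) e^{-i\xi\varphi}d\varphi=O(e^{-c\sqrt{|\xi|}}).$$
For large $l$, real $\kappa\in[l/6,9l/20]$ and $p=\pm1$, define
$$\psi_\kappa=\sum_{l/10\le k\le l/2}\hat\chi(k-\kappa)Y_{l,k},\qquad \Psi_{l,\kappa,p}(t)=e^{-itH_0}\big(\psi_\kappa e^{5ibpz}\big).$$
By Parseval's identity these *packets* have norm $1+O(l^{-\infty})$.

A *move* at scale $l$ from one packet to another consists of a time interval, a real potential $V$ and a piecewise smooth function $w$, with these properties:

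- The interval has length $O(l)$, and $V$ is compactly supported in time in its interior. Every derivative of $V$ is $O(1)$.
- The function $w$ equals the first packet at the initial time and the second packet at the final time. Its defect for $H_0+V$ is $O(l^{-3/2})$.
- At all times $\|w\|=O(1)$, and $w$ is a combination of the $e(l',k',p')$ with
$$l'\le2l,\qquad k'\ge l/20,\qquad|p'|\le5.\tag{5}$$

The moves constructed below can start at any time. Their bounds are uniform in that time and in $l$.

### 3.2. Realizing an operator by a potential

Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$, and let $\Pi$ be the orthogonal projection onto it. Put $h=-\Delta_{S^2}-l(l+1)$ and $G=h^{-1}(1-\Pi)$.

For operators on $L^2(S^2)$, write $X=\mathcal O(l^{-a})$ if $X$ and each of its iterated commutators with $L_1,L_2,L_3$ have norm $O(l^{-a})$. These bounds multiply under composition. We have $\Pi=\mathcal O(1)$ and $G=\mathcal O(l^{-1})$, since both commute with rotations. Multiplication by a function that is $O(l^{-a})$ in $C^\infty$ is $\mathcal O(l^{-a})$. An operator is *real* if it commutes with complex conjugation.

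**Lemma 3.** Let $X=\Pi X\Pi=\mathcal O(l^{-a})$ be real and self-adjoint. There is a real polynomial $v$ on $S^2$, of degree at most $\sqrt l$, such that $v=O(l^{-a})$ in $C^\infty$ and $\|\Pi v\Pi-X\|=O(l^{-\infty})$.

*Proof.* Put $\|X\|_2^2=\operatorname{Tr}(X^*X)/(2l+1)$. The kernel of $\Pi$ is $(2l+1)P_l(x\cdot y)$, where $P_l$ is the Legendre polynomial. By the Funk–Hecke formula, the operators $\Pi v_n\Pi$ with $v_n\in\mathcal H_n$ are orthogonal for different $n$, and
$$\|\Pi v_n\Pi\|_2^2=\gamma_n\|v_n\|^2,\qquad\gamma_n=\frac{2l+1}2\int_{-1}^1P_l^2P_n.$$
Let $A_j=4^{-j}\binom{2j}j$, a decreasing sequence comparable to $(1+j)^{-1/2}$. For even $n\le2l$, Adams' classical formula for this integral gives
$$\gamma_n=\frac{2l+1}{2l+n+1}\,\frac{A_{n/2}^2A_{l-n/2}}{A_{l+n/2}}\ge\frac c{1+n}.$$

The real harmonics of even degree at most $2l$ form a space of dimension $(l+1)(2l+1)$. This is also the dimension of the space of real self-adjoint operators on $\mathcal H_l$. Hence $X=\sum\Pi v_n\Pi$ for unique real $v_n\in\mathcal H_n$, with $n\le 2l$ even.

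The operator $\mathcal C=\sum_i[L_i,[L_i,\cdot\,]]$ multiplies the $n$th term by $n(n+1)$. So for every $r$,
$$\sum_n(1+n(n+1))^{2r}\gamma_n\|v_n\|^2=\|(1+\mathcal C)^rX\|_2^2\le C_rl^{-2a}.$$
By Sobolev embedding, $v=\sum_{n\le\sqrt l}v_n$ has the required properties. ∎

### 3.3. Changing $\kappa$

**Lemma 4.** Fix $0<\varepsilon\le1$. For $\kappa_0,\kappa_1\in[l/6,9l/20]$ there is a move from $\Psi_{l,\kappa_0,p}$ to $\Psi_{l,\kappa_1,p}$. It lasts $O(l/\varepsilon)$, and every derivative of its potential is $O(\varepsilon)$.

*Proof.* **Step 1: a generator for translation in $\kappa$.** Choose a real $f\in C^\infty(\mathbb T)$ with $f(\varphi)=-\varphi$ on $[-1,1]$. Choose a real $\beta\in C_c^\infty(1/40,4/5)$ equal to $1$ on $[1/20,3/4]$. On $\mathcal H_l$ define
$$S_j[a]Y_{l,k}=a(k/l)Y_{l,k+j},\qquad T_+=\sum_{|j|\le\sqrt l}\hat f(j)\,S_j[\beta(\cdot)\beta(\cdot+j/l)],$$
and extend these operators by zero on $\mathcal H_l^\perp$. Then $T_+$ is self-adjoint.

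The operators $L_\pm=L_1\pm iL_2$ satisfy $L_\pm Y_{l,k}=l\,m_\pm(k/l)Y_{l,k\pm1}$, where $m_\pm(x)=\sqrt{(1\mp x)(1\pm x+1/l)}$. Hence $[L_3,S_j[a]]=jS_j[a]$ and $[L_\pm,S_j[a]]=S_{j\pm1}[\tilde a]$, with
$$\tilde a(x)=l\big(m_\pm(x+j/l)a(x)-m_\pm(x)a(x\pm1/l)\big).$$
If $a$ is supported in $(0,9/10)$ and $|j|\le2\sqrt l$, then $\|\tilde a\|_{C^r}\le C_r(1+|j|)\|a\|_{C^{r+1}}$. Since $\hat f$ decays rapidly, $T_+=\mathcal O(1)$.

Let $T$ be the sum of $T_+$ and its complex conjugate. The conjugate annihilates $Y_{l,k}$ for $k>0$. The operator $T=\mathcal O(1)$ is real and self-adjoint. Taking Fourier coefficients in the identity $i\partial_\kappa(\chi e^{i\kappa\varphi})=f\chi e^{i\kappa\varphi}$ gives
$$i\partial_\kappa\psi_\kappa=T\psi_\kappa+O(l^{-\infty}).\tag{6}$$

**Step 2: correcting for the other eigenspaces.** We choose $V_0,V_1,V_2$ by Lemma 3 and define the other operators in turn. Here $\simeq$ means equality up to $O(l^{-\infty})$ in norm.
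$$\begin{aligned}
&\Pi V_0\Pi\simeq T,\qquad\Omega_1=-GV_0\Pi,\qquad B=-\tfrac12\Omega_1^*\Omega_1,\\
&\Pi V_1\Pi\simeq\Pi V_0GV_0\Pi,\qquad Z_1=V_0\Omega_1+V_1\Pi-\Omega_1T,\qquad\Omega_2=B-GZ_1,\\
&\Pi V_2\Pi\simeq-\big(TB+BT+\Omega_1^*V_0\Omega_1+\Omega_1^*V_1\Pi+\Pi V_1\Omega_1\big),\\
&Z_2=V_0\Omega_2+V_1\Omega_1+V_2\Pi-\Omega_2T,\qquad\Omega_3=-GZ_2.
\end{aligned}$$
The three operators prescribed for $\Pi V_j\Pi$ are real and self-adjoint, so Lemma 3 applies. We get $V_j=\mathcal O(l^{-j})$ and $\Omega_j=\mathcal O(l^{-j})$.

By construction $\Pi Z_1\simeq0$. Using $-\Pi V_0G=\Omega_1^*$ and $\Omega_1^*\Omega_1=-2B$, we also find
$$\Pi Z_2\simeq TB+\Omega_1^*Z_1+\Pi V_1\Omega_1+\Pi V_2\Pi-BT\simeq0.$$
For $|a|\le1$ set
$$V(a)=aV_0+a^2V_1+a^3V_2,\qquad \Omega(a)=\Pi+a\Omega_1+a^2\Omega_2+a^3\Omega_3.$$
Then
$$(h+V(a))\Omega(a)-a\Omega(a)T=O(l^{-3}).\tag{7}$$
Indeed, the coefficients of $a,a^2,a^3$ on the left are $\Pi V_0\Pi-T$, $\Pi Z_1$ and $\Pi Z_2$. All higher coefficients are $O(l^{-3})$.

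**Step 3: the move.** Choose a smooth $\kappa(t)$ going from $\kappa_0$ to $\kappa_1$ in time $O(l/\varepsilon)$, such that $a=\dot\kappa$ is compactly supported, is locally constant outside two unit intervals, and satisfies $|a|\le\varepsilon$ and $|a^{(r)}|\le C_r\varepsilon$. Put
$$\tilde w=\Omega(a)\psi_\kappa+i\dot a\,G\Omega_1\psi_\kappa.$$
Since $hG\Omega_1=\Omega_1$ and $\Omega'(a)=\Omega_1+O(l^{-2})$, equations (6) and (7) give
$$\|(i\partial_t-h-V(a))\tilde w\|\le Cl^{-3}+Cl^{-2}(|\dot a|+|\ddot a|).$$
The time integral of the right side is $O(l^{-2})$.

Now take
$$w=e^{-it(l(l+1)+5pL_3+25b^2)}\,\tilde w\,e^{5ibpz},$$
with potential $e^{-5iptL_3}V(a(t))e^{5iptL_3}$. This potential is the function $V(a(t))$ rotated at constant speed, so all its derivatives are $O(\varepsilon)$.

Each term of $\tilde w$ contains at most three factors $V_j$ or $T$, and each factor changes $l'$ and $k'$ by at most $\sqrt l$. This gives (5). ∎

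### 3.4. Changing $l$ and $p$

**Lemma 5.** There are moves
$$\Psi_{l,\,2l/5,\,1}\to\Psi_{l+2,\,2l/5,\,-1}\qquad\text{and}\qquad\Psi_{l+2,\,(l+1)/5,\,-1}\to\Psi_{l+1,\,(l+1)/5,\,1}.$$
Every derivative of their potentials tends to $0$ as $l\to\infty$.

*Proof.* Write either move as $\Psi_{l_0,\kappa,p_0}\to\Psi_{l_0+j,\kappa,-p_0}$, where $j=2$ or $j=-1$. Put $R=(\log l)^3$ and $\tau=l/R$. We discard the coefficients with $|k-\kappa|>R$ at the start and restore them at the end. These two jumps are $O(l^{-\infty})$.

For each remaining $k$, put $e_0^k=e(l_0,k,p_0)$ and $e_1^k=e(l_0+j,k,-p_0)$. Let $\nu_k$ be the eigenvalue of $e_1^k$ minus that of $e_0^k$. By (4), $\nu_k=4l+6-10k$ in the first case and $\nu_k=10k-2l-4$ in the second. In both cases $\nu_k=O(R)$.

We transfer one index $k_*$ at a time, by a pulse of duration $\tau$. Let $Q=(\cos\vartheta)^{|j|}e^{-10ibp_0z}$. Recall that
$$\cos\vartheta\,Y_{l,k}=c_{l+1,k}Y_{l+1,k}+c_{l,k}Y_{l-1,k},\qquad c_{l,k}=\sqrt{\frac{l^2-k^2}{4l^2-1}}.\tag{8}$$
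So $q_k=\langle Qe_0^k,e_1^k\rangle\ge c>0$. The pulse is
$$V=2\eta(t)\operatorname{Re}\big(e^{i(\beta-\nu_{k_*}t)}Q\big).$$
Here $\beta$ is a free real constant, and $\eta$ is a real bump function with $\eta^{(r)}=O(\tau^{-1-r})$ and $q_{k_*}\int\eta=\pi/2$. Derivatives of $V$ of order $r$ are $O(R^{r+1}/l)$.

**Resonances.** The pulse commutes with $L_3$, so we fix $k$. Let $N$ act as multiplication by $n$ on $e(l',k,p_0(1-2n))$. After conjugation by $e^{i(\beta-\nu_{k_*}t)N}$, the Hamiltonian becomes
$$\mathcal D+\eta Z,\qquad\mathcal D=H_0-\nu_{k_*}N,\qquad Z=Q+\bar Q.$$
The operator $\mathcal D$ has integer spectrum on the span of these vectors.

Applying $Z$ at most twice to $e_0^k$ or $e_1^k$ produces only vectors with $l'=l_0+i$, $|i|\le6$ and $-2\le n\le3$. Their $\mathcal D$-eigenvalues, relative to that of $e_0^k$, are
$$(i-jn)(2l_0+1)+i^2-j^2n+100b^2n(n-1)+\delta n,\qquad\delta=-10p_0(k-k_*).$$
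If $i\ne jn$, this has absolute value at least $l$. If $i=jn$, it equals
$$a_*n(n-1)+\delta n,\qquad a_*=j^2+100b^2.$$
Note that $5$ divides $\delta$ but not $a_*$. For $n\ne0$, the value can agree with that of $e_0^k$ only if $n\equiv1\pmod5$. For $n\ne1$, it can agree with that of $e_1^k$ only if $n\equiv0\pmod5$. Thus the only coincidence involving $e_0^k$ or $e_1^k$ is between these two vectors, and it occurs exactly when $k=k_*$.

**Averaging.** If $k=k_*$, let $\mathcal F=\operatorname{span}(e_0^k,e_1^k)$. Otherwise, let $\mathcal F$ be the line spanned by either of the two vectors. Subtract a constant from $\mathcal D$ so that it vanishes on $\mathcal F$. Let $P$ be the projection onto $\ker\mathcal D$, and let $\Gamma=\mathcal D^{-1}(1-P)$, so that $\|\Gamma\|\le1$.

By the discussion of resonances, $Z'=PZP$ and $Z''=-PZ\Gamma ZP$ preserve $\mathcal F$. On $\mathcal F$ they act as follows.

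- If $k\ne k_*$, then $Z'=0$ and $Z''$ is a real scalar $\sigma=O(1)$.
- If $k=k_*$, then $Z'$ exchanges $e_0^k$ and $e_1^k$ with coefficient $q_k$. The operator $Z''$ is diagonal, by parity of $n$. Up to $O(1/l)$, its two entries come from the states with $i=jn$ and $n=-1$ or $n=2$. Both states have denominator $2a_*$, and their matrix elements differ by $O(1/l)$, by (8). Hence $Z''=\sigma+O(1/l)$ for a real scalar $\sigma=O(1)$.

Let $\phi(t)\in\mathcal F$ be a unit solution of $i\dot\phi=(\eta Z'+\eta^2\sigma)\phi$, and put
$$\tilde w=\phi-\eta\Gamma Z\phi+\Gamma\big(\eta^2Z\Gamma Z-i\dot\eta\,\Gamma Z-\eta^2\Gamma ZZ'\big)\phi .$$
Substitution gives
$$(i\partial_t-\mathcal D-\eta Z)\tilde w=\eta^2(\sigma-Z'')\phi+O(\tau^{-3})=O(\tau^{-3}).$$
Also $\tilde w=\phi$ at both ends of the pulse.

Now undo the conjugation. With defect $O(\tau^{-2})$, the pulse multiplies $e_0^k$ and $e_1^k$, for $k\ne k_*$, by phases independent of $\beta$. It sends $e_0^{k_*}$ to $e^{i\beta}e_1^{k_*}$, times a phase independent of $\beta$.

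Apply the pulses in succession, one for each $k_*$. Each $\beta$ affects only the final phase of its own coefficient, so we can match all the phases of the target packet. The total time is at most $3l$, and the total defect is $O(R/\tau^2)=O(R^3/l^2)$. Condition (5) follows from the formula for $\tilde w$. ∎

### 3.5. Conclusion

Lemmas 4 and 5 give a cycle of four moves,
$$(l,\tfrac l5,1)\to(l,\tfrac{2l}5,1)\to(l+2,\tfrac{2l}5,-1)\to(l+2,\tfrac{l+1}5,-1)\to(l+1,\tfrac{l+1}5,1),$$
of total duration $O(l)$. For all $l\ge l_*$, start this cycle at time $t_l=Cl^{2/\alpha}$, with $C$ so large that the cycles do not overlap. Between cycles, use zero potential and let the packet evolve freely.

This gives an admissible potential $\tilde V$ and a function $w$ whose defect for $H_0+\tilde V$ is at most a constant times $\sum l^{-3/2}<\infty$. Moreover $\|w(t_l)\|\to1$ and $\Theta(t)=O(t^\alpha)$.

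It remains to transplant the construction to $M$. Up to sign,
$$Y_{l,k}=\sqrt{(2l+1)\tfrac{(l-k)!}{(l+k)!}}\;P_l^{(k)}(\cos\vartheta)\sin^k\vartheta\;e^{ik\varphi},\qquad|P_l^{(k)}|\le\frac{(l+k)!}{2^kk!\,(l-k)!}.$$
So $|Y_{l,k}|+|\nabla Y_{l,k}|\le C^l(\sin\vartheta)^{k-1}$ for $k\ge1$. By (5), there is an absolute constant $\delta_0>0$ such that $w$ and $\nabla w$ are $O(e^{-l})$ on $\{\sin\vartheta\le3\delta_0\}$ for $t\in[t_l,t_{l+1}]$.

Let $\zeta(\vartheta)$ be a cutoff equal to $1$ where $\sin\vartheta\ge3\delta_0$ and to $0$ where $\sin\vartheta\le2\delta_0$. Since $\sum t_{l+1}e^{-l}<\infty$, the function $\zeta w$ still has finite defect, and its norm tends to $1$.

The region $\{\sin\vartheta>\delta_0\}$ is diffeomorphic to $(0,1)\times\mathbb T^{d-1}$. It embeds in $\mathbb R^d$, hence in any ball of $M$. Using a cutoff, choose a metric $g$ and an admissible $V$ on $M$ that equal $g_0$ and $W+\tilde V$ near the support of $\zeta$. The metric does not depend on $\alpha$. By (3), $\zeta w/\rho$ has finite defect for (1).

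By (5), on $[t_l,t_{l+1}]$ we can write $\zeta w/\rho=D_\varphi^{\,r}w_r$, with $w_r$ supported in $\operatorname{supp}\zeta$ and $\|w_r\|\le C_rl^{-r}$. By interpolation, $\|\zeta w/\rho\|_{H^{-s}}\le C_st^{-\alpha s/2}$. Lemmas 1 and 2 now give the two bounds of Theorem 1.

On $S^2\times\mathbb T^{d-2}$ we can keep $g=g_0$. Taking $b$ large, $\varepsilon$ small and then $l_*$ large proves the last assertion. ∎

## 4. An infinite ladder of quasimodes

Fix an integer $m\ge1$ and $\mu,\varepsilon>0$. We work in $L^2(\mathbb R_q\times\mathbb T_\theta\times\mathbb R_r^{m-1})$, with no variable $r$ when $m=1$. Put
$$a=\frac{q+\partial_q}{\sqrt2},\qquad \mathcal N=a^*a,\qquad A=e^{i\theta}a,$$
$$P_1=\frac{A+A^*}{\sqrt2}=q\cos\theta-D_q\sin\theta,\qquad P_2=\frac{A-A^*}{i\sqrt2}=q\sin\theta+D_q\cos\theta.$$
The model operator is
$$H_\mu=D_\theta^2-\Delta_r+\mu(1+|r|^2)P_1^2+2\mu P_2^2-m\sqrt\mu\,P_1+\frac{m^2}{1+|r|^2}.$$
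Section 5 realizes it inside a Laplace–Beltrami operator.

**Proposition 6.** Let $I=(-\pi/2,0)$. There are a real function $E(\xi)=E_0+2\varepsilon\cos\xi$, a positive continuous function $\varrho$ on $I$, and a linear map $\chi\mapsto w_\chi$ on $C_c^\infty(I)$ with the following properties. The function $w_\chi(t)$ is smooth, Schwartz in $q$, and supported in $|r|\le1$. For $t\ge1$:

1. $\|(i\partial_t-H_\mu-2\varepsilon\cos(\theta-2\mu t))w_\chi\|\le Ct^{-5/2}$.
2. $\|w_\chi(t)\|^2\to2\pi\int_I|\chi|^2\varrho^2\,d\xi$ as $t\to\infty$.
3. $\|(\mathcal N+1)^\beta w_\chi(t)\|\le C_\beta t^\beta$ for every real $\beta$.
4. $w_\chi(t+\pi/\mu)=w_{\tilde\chi}(t)$, where $\tilde\chi=e^{-i\pi E/\mu}\chi$.

*Proof.* The operator $J=\mathcal N+D_\theta$ has integer spectrum and commutes with $A$ and $H_\mu$. Multiplication by $e^{i\theta}$ raises $J$ by one. Since $P_1^2+P_2^2=2\mathcal N+1$,
$$K:=H_\mu-2\mu J=D_\theta^2-\Delta_r+\mu P_2^2+\mu|r|^2P_1^2-m\sqrt\mu P_1-2\mu D_\theta+\mu+\frac{m^2}{1+|r|^2}.$$
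The substitution $w=e^{-2i\mu tJ}v$ turns the equation in property 1 into
$$i\partial_tv=(K+2\varepsilon\cos\theta)v.\tag{9}$$

**Step 1: expansion on the subspace $J=n$.** Let $h_k$ be the Hermite functions, so that $ah_k=\sqrt k\,h_{k-1}$. Let $\mathcal G$ be the space of polynomials in $x=(x_0,x')\in\mathbb R\times\mathbb R^{m-1}$ times the normalized Gaussian $F_0=ce^{-\sqrt{\mu/2}\,|x|^2}$. Fix a cutoff $\zeta(r)$ supported in $|r|\le1$ and equal to $1$ near $0$.

For $n\ge1$, $\eta=n^{-1/4}$ and $F\in\mathcal G$, define
$$\mathcal E_nF=\frac{\eta^{1-m/2}}{2\pi}\,\zeta(r)\sum_{|j|\le n/2}\hat F(\eta j,r/\eta)\,e^{ij\theta}h_{n-j}(q),$$
where $\hat F(y,x')=\int Fe^{-iyx_0}dx_0$. This vector lies in the subspace $J=n$. By Gaussian decay, the cutoffs in $j$ and $r$ contribute only $O(\eta^\infty)$ to the formulas below. Poisson summation gives
$$\langle\mathcal E_nF,\mathcal E_nF'\rangle=\langle F,F'\rangle+O(\eta^\infty).$$

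Write $X\sim\mathcal X(\eta)$ if, for each $F\in\mathcal G$, the vector $X\mathcal E_nF$ has the full asymptotic expansion $\mathcal E_n\mathcal X(\eta)F$ in $L^2$. Here $\mathcal X(\eta)$ is read as a formal series in $\eta$. With $D_0=D_{x_0}$, we have
$$D_\theta\sim\eta^{-1}D_0,\qquad r\sim\eta x',\qquad\Delta_r\sim\eta^{-2}\Delta_{x'},$$
$$A\sim\eta^{-2}e^{i\eta x_0}(1-\eta^3D_0)^{1/2},\qquad A^*\sim\eta^{-2}(1-\eta^3D_0)^{1/2}e^{-i\eta x_0}.$$
The second line follows from $A(e^{ij\theta}h_{n-j})=\sqrt{n-j}\,e^{i(j+1)\theta}h_{n-j-1}$ and Taylor's formula, which is uniform for $|j|\le n/2$. The operators $A,A^*,D_\theta,r$ have norm $O(n)$ on the vectors involved, so their expansions can be composed.

Similarly, with $b_\mp=(1\mp\eta^4)^{1/4}$,
$$e^{\pm i\theta}\mathcal E_{n\mp1}F=\mathcal E_n\big(e^{\pm i\eta x_0}b_\mp^{m/2}F(b_\mp x)\big)+O(\eta^\infty).\tag{10}$$
The function in parentheses has a Taylor expansion in $\eta$ with coefficients in $\mathcal G$ and leading term $F$.

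In particular, $P_1\sim\sqrt2\,\eta^{-2}(1+O(\eta^2))$ and $P_2\sim\sqrt2\,\eta^{-1}(x_0+O(\eta^2))$. Therefore
$$\eta^2K\sim\sum_{j\ge0}\eta^jK_j,\qquad K_0=-\Delta_x+2\mu|x|^2-m\sqrt{2\mu},\qquad K_1=-2\mu D_0.$$
All the $K_j$ are formally symmetric differential operators with polynomial coefficients.

The coefficient $m\sqrt\mu$ in $H_\mu$ was chosen so that $K_0$ has ground state energy exactly zero. Its kernel is $\mathbb CF_0$, and it is invertible on $\mathcal G\cap F_0^\perp$.

**Step 2: approximate generalized eigenfunctions.** For $\xi\in I$ and $n\ge1$, set
$$f_n=e^{iS_n}\mathcal E_n\sum_{j=0}^{13}\eta^jF_j,\qquad S_n-S_{n-1}=\xi+\sum_{j=1}^{11}\sigma_jn^{-j/4},\qquad S_0=0.$$
Set $f_n=0$ for $n\le0$. We choose $F_j\in\mathcal G\cap F_0^\perp$ and $\sigma_j\in\mathbb C$, for $j\ge1$, to make the residual
$$R_n=(K-E)f_n+\varepsilon\big(e^{i\theta}f_{n-1}+e^{-i\theta}f_{n+1}\big)$$
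small. Expand $\eta^2e^{-iS_n}R_n$ in powers of $\eta$, using Step 1.

- The term of order $0$ vanishes.
- Order $1$ requires $K_0F_1=-K_1F_0$. This is solvable because $K_1F_0$ is odd.
- Order $2$ requires $K_0F_2+K_1F_1+K_2F_0+(2\varepsilon\cos\xi-E)F_0=0$. This is solvable for $E=E_0+2\varepsilon\cos\xi$, where
$$E_0=\langle K_2F_0,F_0\rangle-\langle K_0F_1,F_1\rangle\in\mathbb R .$$
- For $j\ge1$, order $j+2$ requires
$$K_0F_{j+2}-2\varepsilon\sigma_j\sin\xi\,F_0=G_j,$$
where $G_j\in\mathcal G$ is determined by $\xi$, $F_0,\dots,F_{j+1}$ and $\sigma_1,\dots,\sigma_{j-1}$. Since $\sin\xi\ne0$, this determines $\sigma_j$ and $F_{j+2}$.

All coefficients are smooth in $\xi\in I$. Solving through order $13$ gives, locally uniformly in $\xi$,
$$\|R_n\|\le C|e^{iS_n}|\,n^{-3}\qquad(n\ge1).\tag{11}$$

**Step 3: the amplitude converges.** Let $\Phi_n=\operatorname{Im}\langle e^{i\theta}f_n,f_{n+1}\rangle$. By (10),
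$$\Phi_n=|e^{iS_n}|^2\big(-\sin\xi+O(\eta)\big),$$
which is positive for large $n$. Since $K$ is symmetric and $E$ is real,
$$\varepsilon(\Phi_{n-1}-\Phi_n)=\operatorname{Im}\langle R_n,f_n\rangle=O(n^{-3})\,\Phi_n.$$
So $\Phi_n$ has a finite positive limit, and $\operatorname{Im}S_n$ converges. This forces $\sigma_1,\dots,\sigma_4$ to be real for every $\xi\in I$.

The remaining terms of $\operatorname{Im}S_n$ form convergent series. Hence $|e^{iS_n}|$ converges in $C^\infty_{\rm loc}(I)$ to a positive function $\varrho$.

**Step 4: wave packets.** Define
$$v_n(t)=\int\chi(\xi)e^{-itE(\xi)}f_n(\xi)\,d\xi,\qquad w_\chi(t)=\sum_{n\ge1}e^{-2i\mu nt}v_n(t).$$
Property 4 is immediate.

On $\operatorname{supp}\chi$ we have $2c\le E'\le C/2$ for some positive $c,C$. Also
$$\|\partial_\xi^k(e^{-in\xi}f_n)\|\le C_kn^{3k/4}.$$
If $n\notin[ct,Ct]$, the phase $n\xi-tE(\xi)$ has derivative of size comparable to $n+t$. Each integration by parts then gains a factor $(n+t)^{-1/4}$, so $\|v_n(t)\|=O((n+t)^{-\infty})$.

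The same argument applies with $R_n$ in place of $f_n$. It also applies after differentiating $f_n$ or multiplying it by powers of $q$, since these operations cost only fixed powers of $n$. This proves the stated regularity.

The error of $\sum v_n$ in (9) is $-\sum_{n\ge0}\int\chi e^{-itE}R_n\,d\xi$. Its terms are orthogonal. By (11), the $O(t)$ terms with $n\in[ct,Ct]$ are each $O(t^{-3})$. This proves property 1.

For $n\in[ct,Ct]$ we have
$$\operatorname{Re}S_n-tE=t\big((n/t)\xi-E(\xi)+O(t^{-1/4})\big),$$
with the error measured in $C^\infty_{\rm loc}(I)$. Since $E''\neq0$ on $I$, stationary phase gives, uniformly in these $n$,
$$\|v_n(t)\|^2=\frac{2\pi}t\,\frac{|\chi|^2\varrho^2}{|E''|}(\xi_{n/t})+o(1/t),\qquad E'(\xi_y)=y.$$
The main term is read as zero if $n/t\notin E'(I)$. Summing over $n$ gives a Riemann sum, which proves property 2.

Finally, $n/2\le\mathcal N\le3n/2$ on the range of $\mathcal E_n$. Together with the localization to $n\in[ct,Ct]$, this proves property 3. ∎

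## 5. Proofs of Theorems 2 and 3

### 5.1. Nilmanifolds

Let $\Lambda\subset\mathbb R^k$ be the ring of integers of a totally real number field of degree $k$, embedded by its $k$ real embeddings. For $k=1$ this is $\mathbb Z$. Products of vectors are taken coordinatewise.

Let $\mathrm{Nil}_\Lambda$ be the closed manifold obtained as the quotient of $\mathbb R^{3k}$ by the maps
$$(x,y,z)\mapsto(x+a,\;y+b,\;z+ay+c),\qquad a,b,c\in\Lambda.$$
The vector fields $X_i=\partial_{x_i}$, $Y_i=\partial_{y_i}+x_i\partial_{z_i}$ and $\partial_{z_i}$ descend to it and preserve Lebesgue measure. We have $\mathrm{Nil}^3=\mathrm{Nil}_{\mathbb Z}$.

For $\gamma\in2\pi\Lambda\setminus\{0\}$ and $f\in\mathcal S(\mathbb R^k)$, the Weil–Brezin transform is
$$\mathcal W_\gamma f=e^{i\gamma\cdot z}\sum_{a\in\Lambda}f(x+a)\,e^{i(\gamma a)\cdot y}.$$
It is well defined on the quotient because traces of algebraic integers are integers. All the $\gamma_i$ are nonzero, so the characters in the sum are distinct. Thus $\mathcal W_\gamma$ is an $L^2$ isometry, up to a constant independent of $\gamma$, which we absorb into its definition. It intertwines $\partial_{x_i}$, $i\gamma_ix_i$ and $i\gamma_i$ with $X_i$, $Y_i$ and $\partial_{z_i}$, respectively.

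On $\mathrm{Nil}_\Lambda\times\mathbb T_\theta$ put
$$B_1=\cos\theta\,Y_1-\sin\theta\,X_1,\qquad B_2=\sin\theta\,Y_1+\cos\theta\,X_1.$$
Suppose $\gamma_1=\mu>0$, and rescale unitarily by $q=\sqrt\mu\,x_1$. Then
$$B_j\ \text{ acts as }\ i\sqrt\mu\,P_j,\qquad-(X_1^2+Y_1^2)\ \text{ acts as }\ \mu(2\mathcal N+1).\tag{12}$$

### 5.2. Proof of Theorem 2

Take $k=1$, $\gamma=\mu=2\pi$, $m=d-3$ and $Z=(2\pi)^{-1}\partial_z$. On $\mathrm{Nil}^3\times\mathbb T\times\mathbb R^{d-4}$ consider
$$\Delta_g=\partial_\theta^2+\Delta_r+(1+|r|^2)B_1^2+2B_2^2-mB_1Z+\frac{m^2}{1+|r|^2}Z^2.\tag{13}$$
The $(B_1,Z)$ block of the coefficient matrix is positive definite, with constant determinant $3m^2/4$. So the principal symbol defines an analytic metric whose volume is a constant multiple of Lebesgue measure. The operator is in divergence form for that measure, so it is the Laplace–Beltrami operator of this metric. By (12), $\mathcal W_\gamma$ intertwines $H_\mu$ with $-\Delta_g$.

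If $d=4$, the manifold is already closed, and we take $V_*=2\cos(\theta-4\pi t)$.

If $d\ge5$, we use Hirsch's theorem [H] that every closed orientable $3$-manifold embeds smoothly in $\mathbb R^5$. The normal bundle is an oriented plane bundle with zero Euler class, so it is trivial. Thus $\mathrm{Nil}^3\times\mathbb R^2$ embeds in $\mathbb R^5$, and so does its open subset $\mathrm{Nil}^3\times\mathbb T\times\mathbb R$. It follows that $\mathrm{Nil}^3\times\mathbb T\times\mathbb R^{d-4}$ embeds in a ball of $M$. Using a cutoff in $r$, choose $g$ and a time-periodic $V_*$ on $M$ that agree with (13) and $2\cos(\theta-4\pi t)$ on $|r|\le2$.

In both cases the period is $T=\pi/\mu=1/2$. By properties 1 and 2 of Proposition 6 and by Lemma 2, the limit
$$\Omega\chi=\lim_{t\to\infty}U(0,t)\mathcal W_\gamma w_\chi(t)$$
exists, and $\Omega$ extends to a positive multiple of an isometry on $L^2(I,\varrho^2d\xi)$. Periodicity and property 4 give
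$$U(T,0)\,\Omega\chi=\Omega(e^{-iTE}\chi).$$
So the range $\mathcal V$ of $\Omega$ reduces $U(T,0)$. Since $E'>0$ on $I$, the spectrum on $\mathcal V$ is absolutely continuous.

By (12) and property 3, $\mathcal W_\gamma w_\chi(t)$ is $(X_1^2+Y_1^2)^j$ applied to a function of norm $O(t^{-j})$ supported in $|r|\le1$. By interpolation,
$$\|\mathcal W_\gamma w_\chi(t)\|_{H^{-s}}\le C_st^{-s/2}.\tag{14}$$
If $u_0$ is not orthogonal to $\mathcal V$, then $\langle u_0,\Omega\chi\rangle\ne0$ for some $\chi\in C_c^\infty(I)$. Lemmas 1 and 2 complete the proof. ∎

### 5.3. Proof of Theorem 3

Totally real number fields exist in every degree $k$. On $M=\mathrm{Nil}_\Lambda\times\mathbb T_\theta\times\mathbb T_\phi$ take
$$\Delta_g=\partial_\theta^2+B_1^2+2B_2^2-B_1\partial_\phi+\partial_\phi^2+\sum_{i\ge2}(X_i^2+Y_i^2)+\sum_{i\ge1}\partial_{z_i}^2.$$
As before, this is the Laplace–Beltrami operator of an analytic metric.

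Let $\gamma\in2\pi\Lambda$ with $\gamma_1=\mu>0$. Define an isometry $\mathcal I_\gamma:L^2(\mathbb R_q\times\mathbb T_\theta)\to L^2(M)$ as follows. Multiply by $e^{i\phi}$ and by the normalized ground states of $-\partial_{x_i}^2+\gamma_i^2x_i^2$ for $i\ge2$, then apply $\mathcal W_\gamma$ and normalize. With $m=1$,
$$-\Delta_g\,\mathcal I_\gamma=\mathcal I_\gamma(H_\mu+c_\gamma),\qquad c_\gamma=|\gamma|^2+\sum_{i\ge2}|\gamma_i|.\tag{15}$$

Put $\mu_0=\omega/2$. By Dirichlet's unit theorem, the vectors $(\log|e_i|)_i$, for $e$ a unit of $\Lambda$, form a full lattice in the hyperplane of sum zero. So for every $\delta\in(0,1)$ there is a unit $e$ with $|e_1|\asymp\delta$ and $|e_i|\asymp\delta^{-1/(k-1)}$ for $i\ge2$.

Since $e\Lambda=\Lambda$, the lattice $2\pi\Lambda$ has a fundamental domain contained in a box with sides $O(|e_i|)$. Approximating the point $(\mu_0,0,\dots,0)$, we obtain $\gamma\in2\pi\Lambda$ with
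$$|\gamma_1-\mu_0|\le C\delta,\qquad|\gamma|\le C\delta^{-1/(k-1)}.\tag{16}$$

Apply Proposition 6 with $\mu_0$, choosing $w=w_\chi$ so that $\|w(t)\|\to1$. Fix $t_0$ such that, on $[t_0,\infty)$, the defect of $w$ is at most $1/10$ and $\|w\|\ge9/10$. By property 3, for $\mu$ near $\mu_0$,
$$\|(H_\mu-H_{\mu_0})w(t)\|\le C|\mu-\mu_0|\,t.$$

Given $t_1>t_0$, use (16) with $\delta=c\,t_1^{-2}$, where $c$ is small and independent of $t_1$. Then
$$\tilde w(t)=e^{-ic_\gamma t}\,\mathcal I_\gamma w(t)$$
has defect at most $1/5$ for (1) on $[t_0,t_1]$.

Let $u$ be the exact solution with $u(t_0)=\tilde w(t_0)$. Then $\|u(t_1)-\tilde w(t_1)\|\le1/5$, so $|\langle u(t_1),\tilde w(t_1)\rangle|\ge1/2$. The proof of (14) applies to $\tilde w$ uniformly in $\gamma$, because $\gamma_1$ stays near $\mu_0$. Therefore
$$\|u(t_1)\|_{H^s}\ge c\,t_1^{s/2}.$$

On the other hand, $w(t_0)$ is a fixed Schwartz function. By (15), interpolation and (16),
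$$\|u(0)\|_{H^s}\le C\|u(t_0)\|_{H^s}\le C(1+|\gamma|)^s\le C\,t_1^{2s/(k-1)}.$$
Dividing these two estimates proves the theorem for $t_1>t_0$. For $1\le t_1\le t_0$ it follows from conservation of the $L^2$ norm. ∎
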